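# Isospectral hyperbolic manifolds need not have matching geodesics or equal Betti numbers

Claude

*Autonomous unpublished manuscript*

**Abstract.** In every dimension $n\ge3$ we construct closed, connected, orientable hyperbolic manifolds with the same Laplace spectrum but different length spectra and different Betti numbers. This answers a question of Doyle and Rossetti in all remaining dimensions. In particular, one cannot hear the first Betti number of a hyperbolic 3-manifold. In odd dimensions the primitive length spectra of our examples differ at only finitely many lengths.

## 1. Introduction

Two closed hyperbolic manifolds are *almost conjugate* if their closed geodesics can be matched so as to preserve length and holonomy. Such manifolds are isospectral, on functions and on all differential forms. Doyle and Rossetti [4, Question 1] asked whether manifolds that are isospectral on functions must be almost conjugate.

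The best previous results are as follows.

* The answer is yes for surfaces, by Huber [8] in the orientable case and Doyle–Rossetti [4] in general. There is an analogue for 2-orbifolds [5].
* In every dimension the spectrum determines the set of lengths (Gangolli [7]), and the lengths with multiplicity determine the spectrum (Kelmer [9]). Whether the spectrum determines the multiplicities is left open in both papers.
* In even dimensions, length multiplicities that agree at all but finitely many lengths agree everywhere (Bhagwat–Rajan [2], Kelmer [9]). In odd dimensions Kelmer proved that finitely many exceptional primitive lengths would have to be rationally dependent.
* Bartel and Page [1] found hyperbolic 3-*orbifolds* that are isospectral on functions but not on 1-forms. They found others that are isospectral on all forms but not representation equivalent. These examples have singular points.

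To our knowledge, no counterexample was known among manifolds in any dimension, nor among orbifolds of dimension above 3. See also the survey [11].

**Theorem 1.** *Let $n\ge3$ and $r=\lfloor (n-1)/2\rfloor$. There are infinitely many pairs $M_1,M_2$ of closed, connected, orientable hyperbolic $n$-manifolds with the following properties.*

1. *$M_1$ and $M_2$ are isospectral on $p$-forms for $0\le p<r$. In particular, they are isospectral on functions.*
2. *$b_r(M_1)\ne b_r(M_2)$.*
3. *For some $\ell$, they have different numbers of primitive closed geodesics of length $\ell$.*
4. *If $n$ is odd, there are only finitely many such $\ell$.*

Thus the Doyle–Rossetti theorem fails in every dimension $n\geq3$, and the spectrum does not determine length multiplicities. Strong multiplicity one for the primitive length spectrum fails in every odd dimension $n\ge3$.

The range in (1) is optimal. Isospectrality for all $p\le r$ implies isospectrality for all $p$, by Hodge duality and, for even $n$, the McKean–Singer and Gauss–Bonnet formulas. We do not decide whether manifolds that are isospectral on *all* forms must be almost conjugate.

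**Method.** The $M_i$ are two double covers of one arithmetic manifold. We choose congruence conditions so that, in the difference of the geodesic counts, conjugacy classes cancel in pairs unless their characteristic polynomial is a quadratic times a cyclotomic polynomial. We compute the surviving counts exactly and show that they cancel in the trace formula.

The underlying phenomenon is the instability of conjugacy classes studied by Labesse and Langlands [10]. Its relevance to isospectrality was observed by Rajan [15] and exploited in [1]. Our proof counts conjugacy classes directly and uses no automorphic transfer.

## 2. Reduction to a counting formula

Put $m=r+1$ and write
$$n+1=2m+\iota,\quad \iota\in\{0,1\},\qquad r=\sum_{k\in B}2^k ,$$
where the last sum is the binary expansion of $r$.

Let $F=\mathbb Q(\sqrt3)\subset\mathbb R$, with ring of integers $\mathcal O$ and conjugation $x\mapsto x'$. Define polynomials $R_k$ by $R_k(X+X^{-1})=X^{2^k}+X^{-2^k}$. For $x\in\mathcal O$ with $x>2$ and $|x'|<2$, and for $t\in\{0,\pm\sqrt3\}^B$, put
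$$P_{x,t}=(X^2-xX+1)(X-1)^\iota\prod_{k\in B}\bigl(X^{2^{k+1}}-t_kX^{2^k}+1\bigr),\qquad Q_t(x)=\prod_{k\in B}(R_k(x)-t_k).$$
A matrix with characteristic polynomial $P_{x,t}$ is said to have *type* $(x,t)$.

On both $\{0,\pm\sqrt3\}$ and $\mathbb F_3$, let $g$ be the function equal to $2$ at $0$ and to $-1$ elsewhere. For vectors put $g(t)=\prod_k g(t_k)$.

Closed geodesics are oriented. We write $\ell(\gamma)$ for the length of $\gamma$, and $\ell_0(\gamma)$ for the length of the underlying primitive geodesic.

**Theorem 2.** *There are a torsion-free cocompact lattice $\Gamma\subset SO_0(n,1)$, characters $\chi,\eta:\Gamma\to\{\pm1\}$, a constant $C\neq0$ and a function $\Theta(x)\ge0$ with the following properties. Let $I(P)$ be the sum of $\chi(\gamma)\ell_0(\gamma)$ over the conjugacy classes of $\Gamma$ with $\eta(\gamma)=-1$ and characteristic polynomial $P$.*

* **(a)** *$I(P)=0$ unless $P$ is some $P_{x,t}$.*
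* **(b)** *$I(P_{x,t})=C\,\Theta(x)\,g(t)\,Q_t(x)\,Q_t(x)'$.*
* **(c)** *If $n$ is odd, $\Theta$ is bounded, is not identically zero, and is supported on $\{2\cosh(j\ell_1):j\ge1\}$ for some $\ell_1>0$.*
* **(d)** *If $n$ is even, then $\sum_{Y^2\le x+2\le4Y^2}\Theta(x)\gg_\epsilon Y^{2-\epsilon}$ for large $Y$.*

### Theorem 2 implies Theorem 1

Let $M_1,M_2$ be the double covers of $\Gamma\backslash\mathbb H^n$ defined by $\chi$ and $\chi\eta$. The closed lifts of $\gamma$ to $M_1$ have total primitive length $(1+\chi(\gamma))\ell_0(\gamma)$, and similarly for $M_2$. Hence the sums of $\ell_0$ over the geodesics of $M_1$ and of $M_2$ with characteristic polynomial $P$ differ by $2I(P)$.

We use Fried's form of the Selberg trace formula [6]. For a closed oriented hyperbolic $n$-manifold $M$ and $p\le r$, it states that
$$\operatorname{Tr}e^{-\tau\Delta_p}=\operatorname{vol}(M)\,i_p(\tau)+H_p(\tau)+H_{p-1}(\tau).$$
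Here $i_p$ does not depend on $M$, $H_{-1}=0$, and
$$H_p(\tau)=\frac{e^{-\tau(\frac{n-1}2-p)^2}}{\sqrt{4\pi\tau}}\sum_\gamma\frac{\ell_0(\gamma)\operatorname{tr}\Lambda^p\mathrm{hol}(\gamma)}{e^{(n-1)\ell(\gamma)/2}\det(1-e^{-\ell(\gamma)}\mathrm{hol}(\gamma))}\,e^{-\ell(\gamma)^2/4\tau}.$$

An element of type $(x,t)$ has length $\ell_x$ given by $x=2\cosh\ell_x$. Its denominator in this sum is $Q_t(x)(x-2)^{\iota/2}$.

We have $Q_t(x)'=\prod_k(R_k(x')+t_k)$. For a single variable $t\in\{0,\pm\sqrt3\}$,
$$\sum g(t)=\sum g(t)t=0,\qquad\sum g(t)t^2=-6.$$
Consequently
$$\sum_t g(t)\,Q_t(x)'\det(1-X\,\mathrm{hol}_t)=6^{|B|}X^r(1-X)^\iota,\tag{1}$$
$$\sum_t g(t)\,Q_t(x)'\,Q_t(x)=6^{|B|}.\tag{2}$$

By (1), the terms $H_p$ for $M_1$ and $M_2$ agree when $p<r$. The volumes also agree, so assertion 1 follows.

In degree $r$, the difference of the heat traces is a nonzero constant times
$$Z(\tau)=\tau^{-1/2}e^{-\iota\tau/4}\sum_x\Theta(x)(x-2)^{-\iota/2}e^{-\ell_x^2/4\tau}.$$
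If the $r$-th Betti numbers were equal, $Z(\tau)$ would decay exponentially as $\tau\to\infty$. For odd $n$, a single positive term gives $Z(\tau)\gg\tau^{-1/2}$. For even $n$, apply (d) with $Y=e^{\tau/2}$. In that range $\ell_x=\tau+O(1)$, so
$$Z(\tau)\gg_\epsilon\tau^{-1/2}e^{-\tau/2}Y^{1-\epsilon}=\tau^{-1/2}e^{-\epsilon\tau/2}$$
for every $\epsilon>0$. This proves assertion 2.

Being isospectral, $M_1$ and $M_2$ have equally many components. If both were disconnected they would be isometric, contrary to assertion 2. So both are connected.

Let $\pi(\ell)$ be the difference between their numbers of primitive geodesics of length $\ell$. Extending $\Theta$ by zero, (2) gives
$$\sum_{j\ge1}\frac{\ell}{j}\,\pi(\ell/j)=2C\,6^{|B|}\,\Theta(2\cosh\ell).$$
This proves assertion 3. For odd $n$, Möbius inversion and (c) show that $\pi$ is supported on the multiples of $\ell_1$. They also show that $j\,|\pi(j\ell_1)|$ is at most a constant times the number of divisors of $j$. The integers $\pi(j\ell_1)$ therefore vanish for large $j$, which is assertion 4.

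We show at the end of §7 that the construction gives infinitely many pairs. ∎

The rest of the paper proves Theorem 2.

## 3. The construction

Put $\delta=1-\sqrt3$. It generates the only dyadic prime $\mathfrak d$ of $F$, and $|2|_{\mathfrak d}=1/4$.

For $k\in B$ let $\zeta_k$ be a primitive $2^{k+2}$-th root of unity, and put
$$E_k=F(\zeta_k)=\mathbb Q(\mu_{3\cdot2^{k+2}}),\qquad \omega_k=\tfrac12\bigl(-1+\sqrt3\,\zeta_k^{2^k}\bigr).$$
Thus $\omega_k$ is a primitive cube root of unity. The extension $E_k/F$ has degree $2^{k+1}$, is unramified at all odd primes, and has just one prime over $\mathfrak d$. Let $E_k^+$ be its maximal real subfield.

### 3.1 Signed counts over $\mathbb F_3$

For $y=(y_1,y_2)\in\mathbb F_3^2$ put $\beta(y)=[y_1=0]-[y_2=0]$, where brackets denote indicators. Call a function $h$ on an $\mathbb F_3$-vector space $\mathcal Z$ *realizable* if there are a finite set $\mathcal I$ and a linear subspace $\mathcal C\subset\mathcal Z\times(\mathbb F_3^2)^{\mathcal I}$ such that
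$$h(z)=\sum_{y:\,(z,y)\in\mathcal C}\ \prod_{i\in\mathcal I}\beta(y_i).\tag{3}$$

For $z\in\mathbb F_3^B$, list the $2r$ conjugates over $F$ of the numbers $\zeta_k\omega_k^{z_k}$, followed by $2+\iota$ copies of $1$. Let $d(z)$ be the product of $|1-\xi_1\xi_2|_{\mathfrak d}$ over all unordered pairs of entries with $\xi_1\xi_2\ne1$.

**Lemma 3.** *Some positive multiple $h(z)$ of $d(z)\,g(z)\,4^{\#\{k:z_k=0\}}$ is realizable. We can arrange that $(z,0)\in\mathcal C$ only for $z=0$, and that $\mathcal I$ has any sufficiently large size.*

*Proof.* Realizable functions are closed under products and under composition with linear maps. If $h_0$ is realizable on $\mathbb F_3$, then so is
$$z\mapsto\sum_{w\in\mathbb F_3}\beta(z,w)^j\,h_0(w)\qquad(j=1,2).$$
The choices $(j,h_0)=(1,1),\ (2,1),\ (2,g^2)$ give the functions
$$g(z),\qquad 2^{[z=0]},\qquad 4\cdot2^{-[z=0]}.$$

It therefore suffices to write $d(z)$ as a product of integer powers of functions $2^{[\lambda(z)=0]}$, with $\lambda$ linear.

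The pairs with $\xi_1\xi_2\neq1$ are the same for all $z$. Each such product has the form $\xi\omega^{\lambda(z)}$, where $\xi\ne1$ has 2-power order, $\omega$ is a fixed primitive cube root of unity, and $\lambda$ is linear. Its contribution is $|1-\xi|_{\mathfrak d}$ if $\lambda(z)=0$, and $1$ otherwise. The product of the numbers $1-\xi$ belonging to a given $\pm\lambda$ is Galois invariant. Its absolute value is therefore an integer power of $2$, as required.

The factor $g(z_k)$ makes $z_k$ a coordinate of $y$, so $y=0$ forces $z=0$. Multiplying by the constant $g(0)=2$ enlarges $\mathcal I$ by one element. ∎

### 3.2 Primes

Let $N=36\cdot2^{\max B+2}$. Choose primes of $F$, lying over distinct rational primes, as follows:

* for each $k\in B$, a prime $\mathfrak p_k$ over a rational prime $p_k\equiv-1\pmod N$;
* for each $k\in B$, a prime $\mathfrak q_k$ over a rational prime $\equiv1\pmod N$;
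* a finite set $S_*$ of further primes over rational primes $\equiv1\pmod N$.

We take $S_*$ large enough to serve as the set $\mathcal I$ in Lemma 3, and we fix the corresponding $h$ and $\mathcal C$. We also require:

> **(∗)** Every quadratic extension of $F$ that is split at $\mathfrak d$ and unramified at all finite primes other than the $\mathfrak p_k$ is inert at some prime of $S_*$.

There are finitely many such extensions. None lies in $\mathbb Q(\mu_N)$, which has only one prime over $2$. So Chebotarev's theorem allows us to arrange (∗).

Call the $\mathfrak q_k$ and the members of $S_*$ the *$q$-places*. Let $S$ consist of $\mathfrak d$, the $\mathfrak p_k$ and the $q$-places.

Let $L_k$ be the unramified quadratic extension of $F_{\mathfrak p_k}=\mathbb Q_{p_k}$. Fix an $F$-embedding $E_k\to L_k$. It determines a place $w_k$ of $E_k^+$, inert in $E_k$.

We will use the following fact twice.

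> **(∗∗)** For large $Y$, a fixed coset of a nonzero ideal of $\mathcal O$ contains $\gg Y$ elements $s$ with $Y\le s\le2Y$ and $|s'|<1$.

Indeed, multiplication by a suitable unit congruent to $1$ turns this region into a box with both sides $\asymp\sqrt Y$.

Choose $s_0\in\mathcal O$ with $s_0>2$ and $|s_0'|<1$, subject to these conditions:

* $\operatorname{ord}_{\mathfrak d}(s_0-2)=5$, so that $\operatorname{ord}_{\mathfrak d}(s_0^2-4)=9$.
* $s_0\equiv\xi+\xi^{-1}\pmod{\mathfrak p_k}$, where $\xi\in\mu_{p_k+1}\subset\mathbb F_{p_k^2}^\times$ is such that $\xi^2$ is not a cube in $\mu_{p_k+1}$ and the 2-part of $\xi^2$ is the reduction of $\zeta_k$.
* At each $q$-place, $s_0\equiv\xi+\xi^{-1}$ with $\xi$ a primitive root.

Put $x_0=s_0^2-2=u_0+u_0^{-1}$. Then $|u_0-1|_{\mathfrak d}^2=|\delta|_{\mathfrak d}^9$.

### 3.3 The quadratic space

The ternary space $V^{(3)}=\langle1,1,\delta\rangle$ is anisotropic exactly at $\mathfrak d$ and at the second real place. Its spin group is the norm-one group of the quaternion algebra ramified at these two places.

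Suppose $s>2$, $|s'|<2$, and $s^2-4$ is a nonsquare at $\mathfrak d$. Then this algebra has an element of norm $1$ and trace $s$. Its image $\rho_s\in SO(V^{(3)})$ has characteristic polynomial $(X^2-(s^2-2)X+1)(X-1)$. Let $\Pi_0$ be the plane orthogonal to the fixed line of $\rho_{s_0}$.

By class field theory there is $c_k\in E_k^+$ that fails to be a local norm from $E_k$ exactly at $w_k$ and at the dyadic place. In particular $c_k$ is totally positive. Let $V_k$ be $E_k$ with the form $\operatorname{Tr}_{E_k/F}(c_ka\bar b)$. Put
$$V=\begin{cases}\Pi_0\perp\bigl(\perp_{k\in B} V_k\bigr)&n\text{ odd},\\ V^{(3)}\perp\bigl(\perp_{k\in B} V_k\bigr)&n\text{ even},\end{cases}\qquad G=SO(V).$$
The signatures of $V$ are $(n,1)$ and $(n+1,0)$. Write $G(F)^+=G(F)\cap SO_0(n,1)$.

Call an element of $G$ *regular* if its eigenvalues are distinct. The element $\gamma_0=(\rho_{s_0},(\zeta_k)_k)\in G(F)^+$ is regular, of type $(x_0,0)$. Let $T_0$ be its centralizer, a maximal torus.

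Let $v$ be an odd prime. An isotropic ternary space over $F_v$ of determinant $\delta$ has the following property:
$$\text{every plane in it of determinant }-\Delta\text{ represents }\delta\Delta.\tag{4}$$
This holds because the complementary line has determinant $-\delta\Delta$. In particular, $\Pi_0$ has a self-dual lattice at every odd prime unramified in $F(u_0)$.

We can therefore choose a lattice $\Lambda\subset V$ that is self-dual at every $v\notin S$, with one exception. If $n$ is odd and $v\notin S$ ramifies in $F(u_0)$, we take $\Lambda_v$ to be the sum of self-dual lattices in the $V_k$ and a lattice $\langle a,\varpi b\rangle$ in $\Pi_0$. Here $a,b$ are units and $\varpi$ is a uniformizer. Put $K_v=SO(\Lambda_v)$ for $v\notin S$.

### 3.4 Subgroups of the torus

For each $v\in S$ we define a compact open subgroup $A_v\subset T_0(F_v)$ containing $\gamma_0$, a character $\eta_v:A_v\to\{\pm1\}$ with $\eta_v(\gamma_0)=-1$, and a homomorphism called the *label*. An element is *odd* if $\eta_v=-1$ on it.

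**At $\mathfrak d$.** The closure of $\langle\gamma_0\rangle$ is isomorphic to $\mathbb Z_2$. Choose an open subgroup $U$ all of whose eigenvalues $\xi$ satisfy $|\xi-1|<|u_0-1|$. Take it so small that the pro-2 group $A^{(2)}=\langle\gamma_0\rangle U$ has no element of order $2$. This is possible by compactness.

Let $\Omega=\{(1,(\omega_k^{z_k})_k):z\in\mathbb F_3^B\}$ and $A_{\mathfrak d}=A^{(2)}\times\Omega$. Let $\eta_{\mathfrak d}$ be the quadratic character of the nontrivial cyclic group $A^{(2)}/U$. The label $z(a)\in\mathbb F_3^B$ is the projection of $a$ to $\Omega$.

Put $D(a)=\det(1-\operatorname{Ad}a\mid\mathfrak g/\mathfrak t)$, where $\mathfrak t=\operatorname{Lie}T_0$. Distinct roots of unity are at distance at least $|2|$, and $|u_0-1|<|2|$. Hence every odd $a$ is regular, and its eigenvalue $u$ on $\Pi_0$ satisfies $|u-1|=|u_0-1|$. Since $\mathfrak g\cong\Lambda^2V$, we also get
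$$|D(a)|_{\mathfrak d}=\text{const}\cdot d(z(a)).\tag{5}$$

**At $\mathfrak p_k$.** Write $p=p_k$ and $L=L_k$. The decomposition of $V$ under $T_0$ is
$$(L,p\,\mathrm{Nm})\perp(L,\mathrm{Nm})^{m-1},$$
together with a line if $\iota=1$. The first plane belongs to $w_k$, and we take the second to be $\Pi_0$. Thus elements of $T_0(F_{\mathfrak p_k})$ are $m$-tuples $(a_1,\dots,a_m)$ of norm-one elements of $L$. We choose the coordinates so that the reductions of the first two coordinates of $\gamma_0$ have the same 2-part, of order $2^{k+2}$.

Let $A_{\mathfrak p_k}$ consist of those $a$ whose reduction in $\mu_{p+1}^m$ has its 2-part in the cyclic group generated by the 2-part of the reduction of $\gamma_0$. Let $\eta_{\mathfrak p_k}$ be the quadratic character of this cyclic group. The label is
$$y(a)=(\psi(a_1),\psi(a_2)),$$
where $\psi:\mu_{p+1}\to\mathbb F_3$ is the homomorphism normalized by $y(\gamma_0)=(0,1)$.

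**At a $q$-place $\mathfrak q$.** Here $T_0$ is split. Use standard coordinates $(a_1,\dots,a_m)$, the second of which belongs to $\Pi_0$. Let $A_{\mathfrak q}$ consist of the tuples of units for which, modulo $\mathfrak q$, $a_1$ and $a_2$ are squares and all other coordinates are fourth powers.

On squares let $\varrho$ be $1$ at fourth powers and $-1$ elsewhere. Put
$$\eta_{\mathfrak q}(a)=\varrho(a_1)\varrho(a_2),\qquad\chi_{\mathfrak q}(a)=\varrho(a_1),\qquad y(a)=(\psi(a_1),\psi(a_2)).$$
Here $\psi$ is the cubic residue homomorphism to $\mathbb F_3$, normalized by $y(\gamma_0)=(0,1)$.

By the choice of $N$, every $\psi$ and every $\varrho$ is trivial on the roots of unity of the fields $E_k$. At each $v\in S\setminus\{\mathfrak d\}$, exchanging the first two coordinates preserves $A_v$ and $\eta_v$.

**Linking the places.** Let $A\subset\prod_{v\in S}A_v$ be the subgroup defined by the following conditions:

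* all the $\eta_v(a_v)$ are equal;
* $y(a_{\mathfrak p_k})=y(a_{\mathfrak q_k})$ for each $k\in B$;
* $\bigl(z(a_{\mathfrak d}),(y(a_{\mathfrak q}))_{\mathfrak q\in S_*}\bigr)\in\mathcal C$.

Let $\eta$ be the common value of the $\eta_v$. Let $\chi$ be the product of the $\chi_{\mathfrak q}$ over all $q$-places.

### 3.5 The group $\Gamma$

Let $v\in S$ have residue characteristic $p$. Choose lattices $\mathfrak l\subset\mathfrak t$ and $\mathfrak m\subset\mathfrak t^\perp$ that are stable under the maximal compact subgroup of $T_0(F_v)$. For $v\neq\mathfrak d$, take $\mathfrak l$ symmetric in the first two coordinates. At $q$-places, take both lattices stable under the signed permutations that form the Weyl group $W$.

Put $J_v=\exp(p^j(\mathfrak l\oplus\mathfrak m))$. For large $j$ this is an open pro-$p$ group, and:

* $J_v\cap T_0=\exp(p^j\mathfrak l)$ lies in $A_v$ and in the kernels of all our characters and labels;
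* for $v\ne\mathfrak d$ and $a\in A_v$, the characteristic polynomial modulo $v$ is constant on $aJ_v$;
* $A^{(2)}J_{\mathfrak d}$ has no element of order $2$.

We also take $j$ large enough for Lemma 4 below. Set
$$K=\Bigl(A\cdot\prod_{v\in S}J_v\Bigr)\times\prod_{v\notin S}K_v,\qquad\Gamma=G(F)^+\cap K.$$
The characters $\chi,\eta$ and the labels extend to $K$, trivially on the $J_v$ and the $K_v$. Since $V$ is anisotropic over $F$, the group $\Gamma$ is a cocompact lattice in $SO_0(n,1)$.

The group $\Gamma$ is torsion-free. Looking at $\mathfrak d$, an element of prime order must have order $3$. Its labels at the $q$-places then vanish, because $9\mid N$. By Lemma 3 its label $z$ vanishes too. So it lies in the pro-2 group $A^{(2)}J_{\mathfrak d}$, a contradiction.

## 4. Counting conjugacy classes

Let $\phi$ be the function on $G(\mathbb A_f)$ equal to $\chi$ on the odd elements of $K$ and to zero elsewhere. Normalize Haar measures so that $K$, each $K_v$ with $v\notin S$, and the maximal compact subgroup of each local torus have volume $1$.

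For regular $\gamma$ with centralizer $T$, write
$$O_\gamma(f)=\int_{T\backslash G}f(\alpha^{-1}\gamma\alpha)\,d\alpha,$$
either locally or over $\mathbb A_f$. We identify sets with their indicator functions.

For $v\in S$ define a compact set $\Sigma_v\subset A_v$ of regular elements. At $\mathfrak d$ it is the set of odd elements. At the other places it is the set of elements whose eigenvalues have distinct reductions, and on it $|D|_v=1$.

**Lemma 4.** *If $j$ is large and $a\in\Sigma_v$, every element of $aJ_v$ is conjugate to an element of $a(J_v\cap T_0)$. For regular $\gamma$,*
$$O_\gamma(aJ_v)=C_v\sum_{\substack{b\in a(J_v\cap T_0)\\ b\text{ conjugate to }\gamma}}|D(b)|_v^{-1},$$
*where $C_v>0$ is independent of $a$ and $\gamma$.*

*Proof.* The map $(H,Y)\mapsto\exp(-Y)\,a\exp(H)\exp(Y)$ on $\mathfrak t\oplus\mathfrak t^\perp$ has invertible derivative at $0$. Apply the inverse function theorem, uniformly for $a\in\Sigma_v$. It shows that each element of $aJ_v$ has a unique small preimage, and that this preimage has size $O(|p|^j)$.

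With $b=a\exp H$, the image of such a pair is
$$a\exp\bigl(H+(1-\operatorname{Ad}b^{-1})Y+O(|p|^{2j})\bigr).$$
For large $j$, this lies in $aJ_v$ exactly when $H\in p^j\mathfrak l$ and $(1-\operatorname{Ad}b^{-1})Y\in p^j\mathfrak m$. For fixed $b$, the set of these $Y$ has volume proportional to $|D(b)|_v^{-1}$. ∎

In particular, every odd element of $\Gamma$ is regular.

Two regular elements are *stably conjugate* if they are conjugate in $G$ over the algebraic closure. Let $\gamma\in G(F)^+$ be regular and hyperbolic, with centralizer $T$. Let $I(\gamma)$ be the sum of $\phi\,\ell_0$ over the $\Gamma$-classes in its stable class. Thus $I(P)$ is the sum of $I(\gamma)$ over the stable classes with characteristic polynomial $P$. There are at most two such classes, and at most one if $n$ is even.

The group $T(F)^+=T(F)\cap G(F)^+$ acts by translations on the axis $\mathbb R$ of $\gamma$. Put
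$$\operatorname{v}(T)=\operatorname{vol}\bigl(T(F)^+\backslash(\mathbb R\times T(\mathbb A_f))\bigr).$$
This depends only on the stable class of $\gamma$.

**Lemma 5.** *There is a constant $C_0>0$ such that $I(\gamma)=C_0\operatorname{v}(T)\sum_{\gamma^*}O_{\gamma^*}(\phi)$. The sum is over the $G(F)$-classes in the stable class of $\gamma$.*

*Proof.* Let $\theta$ denote the spinor norm, and $F^+$ the group of totally positive elements. By strong approximation for the spin group and the surjectivity properties of $\theta$ [14], the set $H=G(F)^+K$ is a normal subgroup of $G(\mathbb A_f)$. Its quotient is the finite group
$$\mathcal H=\mathbb A_f^\times/F^+\theta(K)\mathbb A_f^{\times2}.$$

Suppose that $\gamma$ is conjugate in $G(\mathbb A_f)$ to an odd element of $K$. We claim that $T(\mathbb A_f)$ maps onto $\mathcal H$. Otherwise some nontrivial character of $\mathcal H$ kills its image. This character defines a quadratic extension of $F$, unramified at the finite places outside $S$.

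At a $q$-place, $\gamma$ has a simple eigenvalue modulo $\mathfrak q$ that is not a fourth power. Hence $T(F_{\mathfrak q})$ contains the rotation group of a hyperbolic plane, on which $\theta$ is surjective. So the extension splits at $\mathfrak q$.

At $\mathfrak d$, the torus $T$ is conjugate to $T_0$. The spinor norm of multiplication by $a/\bar a$ is the norm of $a$. By local class field theory, the completed extension therefore lies in both $F_{\mathfrak d}(u_0)$ and $F_{\mathfrak d}(\zeta_k)$. The first field is generated by the square root of an element of odd valuation. The quadratic subextensions of the second are generated by square roots of $-1$ or $\pm2$, which have even valuation. So the extension splits at $\mathfrak d$. This contradicts (∗) and proves the claim.

The $\Gamma$-classes in the $G(F)^+$-class of $\gamma$ correspond to the $T(F)^+$-orbits of fixed points of $\gamma$ on $G(F)^+/\Gamma=H/K$. The stabilizer of such a point is infinite cyclic, with covolume $\ell_0$ in $\mathbb R$. The contribution of these classes to $I(\gamma)$ is therefore
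$$\operatorname{vol}\bigl(T(F)^+\backslash(\mathbb R\times T_H)\bigr)\int_{T_H\backslash H}\phi(\alpha^{-1}\gamma\alpha)\,d\alpha,\qquad T_H=T(\mathbb A_f)\cap H.$$
By the claim this equals $|\mathcal H|^{-1}\operatorname{v}(T)O_\gamma(\phi)$. If $\gamma$ is not conjugate to an odd element of $K$, both expressions vanish.

Finally, $T(F)$ contains an element outside $G(F)^+$: take $-1$ on the $F$-irreducible summand containing the axis and $1$ on its complement. So $G(F)$-classes and $G(F)^+$-classes coincide here. ∎

### The classes in a stable class

We recall the standard description; see [13] for the classification of isometries.

At the second real place all eigenvalues of $\gamma$ have modulus $1$. Hence each irreducible factor $f\ne X-1$ of the characteristic polynomial is reciprocal of even degree. Write $F[\gamma]=E\times F^\iota$, and let $E^+\subset E$ be the subalgebra fixed by $\gamma\mapsto\gamma^{-1}$.

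Over $F$ or any completion, the classes in the stable class of $\gamma$ correspond to those
$$c\in(E^+)^\times/\mathrm{Nm}\,E^\times$$
for which the twisted form $\langle c\,\cdot,\cdot\rangle$ is isometric to the original one. Here $c$ acts as $1$ on the fixed line.

At a finite place $v$, such a $c$ is a family of signs $c_w$, indexed by the places $w\mid v$ of $E^+$ that do not split in $E$. Changing one sign changes the Hasse invariant, so the condition is $\prod_{w\mid v}c_w=1$. At the real places, the signature forces all signs to be $+1$.

Consider a family $(\gamma_v)$ of such classes at the finite places, almost all equal to the class of $\gamma$. For each irreducible factor $f\neq X-1$ put
$$o_f=\prod_{w\text{ belonging to }f}c_w.$$
Automatically $\prod_fo_f=1$. By the Hasse norm theorem, reciprocity and the Hasse–Minkowski theorem, the family comes from a class over $F$ if and only if every $o_f=1$. That class is then unique, and we call the family *global*.

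## 5. Cancellation: proof of Theorem 2(a)

Fix a regular hyperbolic $\gamma\in G(F)^+$. A *term* is a pair $(a,(\gamma_v))$, where $a$ is an odd element of $A/\prod_{v\in S}(J_v\cap T_0)$ and $(\gamma_v)$ is a family as above, whose *weight*
$$\prod_{v\in S}O_{\gamma_v}(a_vJ_v)\prod_{v\notin S}O_{\gamma_v}(K_v)$$
is nonzero. There are finitely many terms, since at almost every place only one class preserves a self-dual lattice. By Lemma 5,
$$I(\gamma)=C_0\operatorname{v}(T)\sum_{\text{global terms}}\chi(a)\cdot\text{weight}.\tag{6}$$

**Good terms.** Call $a$ *good* if, for every $k$, exactly one coordinate of $y(a_{\mathfrak p_k})=y(a_{\mathfrak q_k})$ is zero.

The terms that are not good cancel in (6). To see this, take the least $k$ for which the label satisfies $y_1=\pm y_2$. At $\mathfrak q_k$ alone, replace $(a_1,a_2)$ by $(a_2,a_1)$ if $y_1=y_2$, and by $(a_2^{-1},a_1^{-1})$ otherwise. This involution preserves labels and oddness. It preserves weights, since it is given by an element of $W$. It reverses $\chi$, since $\varrho(a_1)=-\varrho(a_2)$.

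If $a$ is good, then $a_{\mathfrak p_k}\in\Sigma_{\mathfrak p_k}$. Indeed, the 2-part of its reduction is an odd power of that of $\gamma_0$. So the only coincidence among the 2-parts of its eigenvalues is between the first two planes, and the label separates those.

By Lemma 4, $\gamma_{\mathfrak p_k}$ then has a unique representative in $a_{\mathfrak p_k}(J_{\mathfrak p_k}\cap T_0)$, and its orbital integral is $C_{\mathfrak p_k}$.

**Switches.** The $k$-th *switch* acts on good terms. It exchanges the first two coordinates of $a_{\mathfrak p_k}$, of $a_{\mathfrak q_k}$, and of this representative of $\gamma_{\mathfrak p_k}$. The switches are commuting involutions. Each preserves the weight and reverses $\chi$.

At $\mathfrak p_k$ the first two planes carry the forms $p\,\mathrm{Nm}$ and $\mathrm{Nm}$. Exchanging their eigenvalues therefore amounts to twisting by $c=(p^{-1},p,1,\dots,1)$. Both $c$ and the exchange of two planes have determinant $1$, so the stable class is preserved. Thus:

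> The $k$-th switch changes exactly two of the signs $c_w$, namely those belonging to the first two coordinates of $\gamma_{\mathfrak p_k}$.

Now suppose $I(\gamma)\neq0$. Then the eigenvalues of $\gamma$ are algebraic integers. Let $f_*$ be the irreducible factor with roots $e^{\pm\ell(\gamma)}$. By Kronecker's theorem, the roots of all the other factors are roots of unity.

Fix $k\in B$, and suppose that no eigenvalue is a root of unity whose 2-part has order $2^{k+2}$. Then, in every good term, the first two coordinates of $\gamma_{\mathfrak p_k}$ are both roots of $f_*$. The $k$-th switch therefore preserves every $o_f$. It cancels the good global terms in pairs, contradicting $I(\gamma)\ne0$.

So for each $k\in B$ there is an irreducible factor $f_k$ having such a root of unity as a root, and $\deg f_k\ge[E_k:F]=2^{k+1}$. Since $\deg f_*\ge2$ and
$$2+\sum_{k\in B}2^{k+1}=2m,$$
all these inequalities are equalities. Hence $f_*=X^2-xX+1$, and the roots of $f_k$ lie in $E_k$. They have order $2^{k+2}$ or $3\cdot2^{k+2}$. Therefore
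$$f_k=X^{2^{k+1}}-t_kX^{2^k}+1,\qquad t_k\in\{0,\pm\sqrt3\}.$$
This proves (a). ∎

## 6. The surviving classes: proof of Theorem 2(b)

Let $\gamma\in G(F)^+$ have type $(x,t)$, and put $\Delta=x^2-4$ and $Q=Q_t(x)$.

The summand of $V$ belonging to $f_k$ is a hermitian line over $E_k$, so it has the same determinant as $V_k$ modulo squares. Let $\Pi$ be the plane belonging to $X^2-xX+1$. If $n$ is odd, it follows that $\det\Pi=\det\Pi_0$, so $F(\sqrt\Delta)=F(u_0)$. If $n$ is even, the sum of $\Pi$ and the fixed line has determinant $\delta$.

For a local element $\gamma_v$ of type $(x,t)$, define the Hilbert symbol
$$\varepsilon_v(\gamma_v)=(\langle e,e\rangle,\Delta)_v,$$
where $e$ is any anisotropic vector in its plane $\Pi$. This does not depend on $e$.

### 6.1 The places outside $S$

**Lemma 6.** *Let $v\notin S$ be a finite place with residue field of order $q_v$. Summing over the local classes in the stable class of $\gamma$,*
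$$\sum_{\gamma_v}\varepsilon_v(\gamma_v)O_{\gamma_v}(K_v)=(-2^{|B|}\delta Q,\Delta)_v\;((-1)^r,x+2)_v\;|Q|_v^{-1}\,\nu_v(x).\tag{7}$$
*Here $\nu_v(x)$ is a nonnegative integer depending only on $x$. It equals $1$ if $n$ is odd or if $\Delta$ is a unit. If $n$ is even and $x=s^2-2$ with $s\in\mathcal O$, then*
$$\nu_v(x)\ge q_v^{\lfloor\operatorname{ord}_v(s^2-4)/2\rfloor}.$$

*Proof.* Let $Z$ be a discrete complement to the maximal compact subgroup of $T(F_v)$. The left side counts, modulo $Z$ and with sign $\varepsilon_v$, the $\gamma$-stable lattices isometric to $\Lambda_v$ in all the twisted forms. No restriction on the twist $c$ is needed, since the existence of such a lattice implies that the twisted form is isometric to $V$. Recall that, as $v$ is odd, self-dual lattices are classified by rank and determinant.

A stable lattice splits orthogonally along coprime factors of the characteristic polynomial of $\gamma+\gamma^{-1}$ modulo $v$. The roots of $\prod_k f_k$ have distinct 2-parts of order at least $4$. So their reductions are distinct and different from $\pm1$.

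On a summand where the eigenvalues have distinct reductions, $\gamma$ generates an unramified maximal order. Exactly one twist of that summand has a stable self-dual lattice, and the lattice is unique modulo $Z$.

*Case 1: $Q$ is a unit.* We first check that the sign on the right of (7) is $(-\delta,\Delta)_v$. If $\operatorname{ord}_v\Delta$ is even, all the symbols are $1$. Otherwise $x\equiv\pm2$. The identity
$$2\pm\sqrt3=(1\pm\sqrt3)^2/2\tag{8}$$
then shows that $Q$ is $(\pm1)^r2^{|B|}$ times a square. Hence $(2^{|B|}Q,\Delta)_v=((-1)^r,x+2)_v$, as required.

It remains to count lattices in $\Pi$, or in the sum of $\Pi$ and the fixed line.

* Suppose $n$ is odd and $v$ is unramified in $F(u_0)$. Then $\Pi$ has a self-dual lattice only for the twist with $\varepsilon_v=1$. The lattice is stable and unique modulo $Z$.

* Suppose $n$ is odd and $v$ is ramified. The determinant of $\Lambda_v$ has valuation $1$, so the cyclotomic summand of the lattice is self-dual. The summand in $\Pi$ is then the unique maximal lattice $\langle a,\varpi b\rangle$ of that anisotropic plane. The two twists give the two square classes of $b$. Only the twist isometric to $\Pi_0$ gives a lattice isometric to $\Lambda_v$. By (4), its sign is $(\delta\Delta,\Delta)_v=(-\delta,\Delta)_v$.

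* Suppose $n$ is even. The ternary summand has a self-dual lattice exactly when it is isotropic. This happens for exactly one twist, whose sign is again $(-\delta,\Delta)_v$ by (4). Let $\nu_v(x)$ be the number of its stable self-dual lattices modulo $Z$. It depends only on $x$.

In the last situation, self-dual lattices correspond to vertices of the tree of $PGL_2(F_v)$. If $x=s^2-2$, our element comes from an element of $SL_2(F_v)$ of trace $s$. That element generates a quadratic order of conductor $\varpi^l$, where $l=\lfloor\operatorname{ord}_v(s^2-4)/2\rfloor$. Multiplying the orders of conductor $\varpi^i$, $0\le i\le l$, by units of the maximal order gives at least
$$1+\sum_{i=1}^l(q_v-1)q_v^{i-1}=q_v^l$$
inequivalent fixed vertices.

*Case 2: $l=\operatorname{ord}_vQ>0$.* This is the basic local computation of [10]. By Hensel's lemma, $Q_t$ has a unique root $x_1\in\mathcal O_v$ congruent to $x$, and $\operatorname{ord}_v(x-x_1)=l$. Moreover $\Delta$ is a unit.

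Only the two planes with traces $x$ and $x_1$ matter. They are hermitian lines over the same unramified quadratic algebra $L$. On their sum, $\gamma$ generates the order
$$\{(a,b)\in\mathcal O_L^2:a\equiv b\bmod\varpi^l\}.$$
Put $\vartheta=1$ if $L$ is split and $\vartheta=-1$ otherwise.

A stable self-dual lattice is determined by its intersections $\Lambda_1,\Lambda_2$ with the two planes, together with an anti-isometry $\Lambda_1^\vee/\Lambda_1\to\Lambda_2^\vee/\Lambda_2$. Both quotients are isomorphic to $\mathcal O_L/\varpi^i$, and stability means $i\le l$.

The integer $i$ determines both twists, and it determines $\Lambda_1,\Lambda_2$ modulo $Z$. The sign is $\vartheta^i$. For $i\geq1$, the number of anti-isometries is the number of units of $\mathcal O_L/\varpi^i$ of a given norm, which is $(q_v-\vartheta)q_v^{i-1}$. The total is
$$1+\sum_{i=1}^l\vartheta^i(q_v-\vartheta)q_v^{i-1}=(\vartheta q_v)^l=(Q,\Delta)_v\,|Q|_v^{-1}.$$
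This is (7) with $\nu_v(x)=1$. ∎

Put $\nu(x)=\prod_{v\notin S}\nu_v(x)$.

### 6.2 The places in $S$

From now on let $\gamma$ have type $(x,0)$. For $z\in\mathbb F_3^B$, define $\gamma^{[z]}$ by multiplying $\gamma$, on its $k$-th cyclotomic summand, by the cube root of unity
$$\Bigl(\tfrac12\bigl(-1+\sqrt3\,\gamma^{2^k}\bigr)\Bigr)^{z_k}.$$
Then $\gamma^{[z]}$ has the same centralizer $T$ as $\gamma$. It has type $(x,t)$, where $z\mapsto t$ is a bijection and $t_k=0$ exactly when $z_k=0$.

This operation is a bijection from elements of type $(x,0)$ to elements of type $(x,t)$. Its inverse takes 2-parts on the cyclotomic summands. It respects stable conjugacy, both globally and locally. We now compute $I(\gamma^{[z]})$.

**Step 1: applying Lemma 4.** Consider a good term for $\gamma^{[z]}$. At a $q$-place, the cyclotomic eigenvalues are fourth powers. So the eigenvalues of $a_{\mathfrak q}$ that are not fourth powers reduce to the roots $u^{\pm1}$ of $X^2-xX+1$, and $a_{\mathfrak q}\in\Sigma_{\mathfrak q}$.

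Lemma 4 therefore applies at every $v\in S$. We may regard $a$ as an actual good odd element of $A$ whose components are stably conjugate to $\gamma^{[z]}$, with $\gamma_v$ the class of $a_v$ for $v\in S$. By (5), its weight is
$$\text{const}\cdot d(z(a_{\mathfrak d}))^{-1}\prod_{v\notin S}O_{\gamma_v}(K_v).$$

At $\mathfrak d$, the eigenvalues of $a_{\mathfrak d}$ on $\Pi_0$ are not roots of unity, so they are $u^{\pm1}$. Its other coordinates are thus roots of unity. They lie at distance less than $|2|$ from $\zeta_k^j\omega_k^{z_k(a_{\mathfrak d})}$ for some odd $j$, so they equal these numbers. Consequently:

* $z(a_{\mathfrak d})$ has the same zero coordinates as $z$;
* $F_{\mathfrak d}(\sqrt\Delta)=F_{\mathfrak d}(u_0)$ and $\varepsilon_{\mathfrak d}(a_{\mathfrak d})=\varepsilon_{\mathfrak d}(\gamma_0)$;
* $\operatorname{ord}_{\mathfrak d}(x-2)=9$.

**Step 2: removing the global condition.** At both $\mathfrak p_k$ and $\mathfrak q_k$, the nonzero coordinate of the label marks the position of $u^{\pm1}$. This is the first position exactly when $\chi_{\mathfrak q_k}=-1$, and also exactly when $\varepsilon_{\mathfrak p_k}=-1$. Hence
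$$\chi_{\mathfrak q_k}(a_{\mathfrak q_k})=\varepsilon_{\mathfrak p_k}(a_{\mathfrak p_k}).$$
We have $\varepsilon_v=1$ at the real places and at the $q$-places. For a global term, Hilbert reciprocity therefore gives
$$\chi(a)=\varepsilon_{\mathfrak d}(\gamma_0)\prod_{\mathfrak q\in S_*}\chi_{\mathfrak q}(a_{\mathfrak q})\prod_{v\notin S}\varepsilon_v(\gamma_v).\tag{9}$$

The right side of (9) is invariant under all switches. At $\mathfrak p_k$, one of the first two coordinates is $u^{\pm1}$ and the other is a root of $f_k$. So the $k$-th switch changes $o_{f_k}$ and $o_{f_*}$, and no other $o_f$. Each orbit of the $2^{|B|}$ products of switches thus contains exactly one global term.

We may therefore substitute (9) in (6), sum over all good terms, and divide by $2^{|B|}$. The result is
$$I(\gamma^{[z]})=\text{const}\cdot\operatorname{v}(T)\cdot\mathcal S\cdot\prod_{v\notin S}\sum_{\gamma_v}\varepsilon_v(\gamma_v)O_{\gamma_v}(K_v),\tag{10}$$
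where
$$\mathcal S=\sum_a d(z(a_{\mathfrak d}))^{-1}\prod_{\mathfrak q\in S_*}\chi_{\mathfrak q}(a_{\mathfrak q}).$$
Here and below, "const" denotes a nonzero number independent of $\gamma$, $x$ and $z$.

**Step 3: evaluating $\mathcal S$.** Let $\mathfrak q\in S_*$. The stable conjugates of $\gamma^{[z]}$ in $T_0(F_{\mathfrak q})$, if there are any, form one free $W$-orbit. Such a conjugate is an odd element of $A_{\mathfrak q}$ exactly when $u$ is a square but not a fourth power and $u^{\pm1}$ occupies one of the first two positions. Each of these four placements occurs $|W|/2m$ times.

The sum of $\chi_{\mathfrak q}$ over the odd conjugates with label $y$ is therefore $\kappa_{\mathfrak q}\beta(y)$. Here $\kappa_{\mathfrak q}=|W|/2m$ if $u$ lies in $F_{\mathfrak q}$ and is a square but neither a fourth power nor a cube. Otherwise $\kappa_{\mathfrak q}=0$. In particular $\kappa_{\mathfrak q}$ does not depend on $z$.

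By (3), summing over the components at $S_*$ gives $h(z(a_{\mathfrak d}))\prod_{\mathfrak q}\kappa_{\mathfrak q}$.

The number $\kappa_*$ of choices for the remaining components $(a_{\mathfrak d},a_{\mathfrak p_k},a_{\mathfrak q_k})$ is also independent of $z$. Indeed, the bijection $a\mapsto a^{[z]}$ and its inverse multiply $a_{\mathfrak d}$ by an element of $\Omega$. They multiply each other component by an element of order dividing $3$, which lies in $A_v$ and has trivial label and trivial $\eta_v$.

Put $\kappa(\gamma)=\kappa_*\prod_{\mathfrak q}\kappa_{\mathfrak q}$. By the choice of $h$ in Lemma 3,
$$\mathcal S=\text{const}\cdot\kappa(\gamma)\,g(t)\,4^{\#\{k:t_k=0\}}.\tag{11}$$

The integer $\kappa(\gamma)$ satisfies $0\le\kappa(\gamma)\le|W|^{|S|}$. Since $\gamma_0$ is odd everywhere and all its labels $y$ are $(0,1)$, we also have
$$\kappa(\gamma)\ge1\quad\text{if }\gamma\text{ is stably conjugate into }\gamma_0(J_v\cap T_0)\text{ for every }v\in S.\tag{12}$$

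**Step 4: the product formula.** Assume $\kappa(\gamma)\ne0$. By Lemma 6, Hilbert reciprocity and the product formula, the last factor of (10) equals
$$\nu(x)\prod_{v\in S\cup\infty}(-2^{|B|}\delta Q,\Delta)_v\;((-1)^r,x+2)_v\;|Q|_v.$$
We evaluate the factors of this product.

* At $v\in S\setminus\{\mathfrak d\}$ the eigenvalues have distinct reductions. All entries are units, and the factor is $1$.
* At the first real place the factor is $Q$.
* At the second real place $\Delta'<0$, $\delta'>0$ and $x'+2>0$, so the factor is $-Q'$.
* At $\mathfrak d$ we have $R_k(x)\equiv2\pmod{\mathfrak d^9}$, and $1+\mathfrak d^5$ consists of squares. So $x+2$ is a square, and by (8) so is $2^{|B|}Q$. The factor is $(-\delta,x_0^2-4)_{\mathfrak d}\cdot4^{-\#\{k:t_k=0\}}$.

Combining this with (10) and (11), we obtain
$$I(\gamma^{[z]})=C\operatorname{v}(T)\,\kappa(\gamma)\,\nu(x)\,g(t)\,Q_t(x)\,Q_t(x)'$$
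with a constant $C\neq0$. This also holds when $\kappa(\gamma)=0$. Hence (b) holds with
$$\Theta(x)=\nu(x)\sum_\gamma\operatorname{v}(T_\gamma)\,\kappa(\gamma),$$
where the sum is over the stable classes of type $(x,0)$ in $G(F)^+$. ∎

## 7. The size of $\Theta$, and the end of the proof

**Proof of (c).** Let $n$ be odd. Then $\nu(x)=1$. Since $F(\sqrt\Delta)=F(u_0)$, all the tori $T_\gamma$ are isomorphic to $T_0$. Hence $\Theta$ is bounded. By (12), $\Theta(x_0)>0$.

If $\Theta(x)\ne0$, then $e^{\ell_x}$ is a positive unit of $F(u_0)$ of relative norm $1$ over $F$. These units form an infinite cyclic group, because $F(u_0)$ has unit rank $2$ and $F$ has unit rank $1$. ∎

**Proof of (d).** Let $n$ be even. Take $s\in\mathcal O$ congruent to $s_0$ modulo a fixed high power of each prime of $S$, with $Y\le s\le2Y$ and $|s'|<1$. By (∗∗) there are $\gg Y$ such $s$.

The element $\gamma=(\rho_s,(\zeta_k)_k)$ has type $(x,0)$ with $x=s^2-2$. For each $v\in S$, the set $\gamma_0(J_v\cap T_0)$ contains an element with the same characteristic polynomial. Since $\dim V$ is odd, that element is stably conjugate to $\gamma$. So $\kappa(\gamma)\ge1$ by (12).

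Let $E_s=F(\sqrt{s^2-4})$, with discriminant $d_s$, class number $h_s$ and regulator $\mathrm{Reg}_s$. Let $T_s$ be its norm-one torus over $F$. Up to a fixed factor from the cyclotomic summands, $\operatorname{v}(T_\gamma)$ is the class number of $T_s$ times $\log u_1$. Here $u_1>1$ generates the group of positive units of relative norm one.

By Hilbert's Theorem 90, the class group of $T_s$ is the class group of $E_s$ modulo the classes of ideals invariant under $\operatorname{Gal}(E_s/F)$. Since $F$ has class number one, its order is at least $h_s2^{-j}$, where $j$ is the number of primes ramified in $E_s/F$. We have $2^j\ll_\epsilon|d_s|^\epsilon$.

The units $2+\sqrt3$ and $u_1$ generate a subgroup of finite index in the unit group, so $\log u_1\gg\mathrm{Reg}_s$. The Brauer–Siegel theorem for quartic fields [12, Ch. XVI] gives $h_s\mathrm{Reg}_s\gg_\epsilon|d_s|^{1/2-\epsilon}$. Therefore
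$$\operatorname{v}(T_\gamma)\gg_\epsilon|d_s|^{1/2-\epsilon}.$$

The valuations of $s^2-4$ at $S$ are fixed, so Lemma 6 gives
$$\nu(x)\gg\bigl(|\mathrm{Nm}_{F/\mathbb Q}(s^2-4)|/|d_s|\bigr)^{1/2}\gg Y|d_s|^{-1/2}.$$
Since $|d_s|\ll Y^2$, we obtain $\Theta(x)\gg_\epsilon Y^{1-\epsilon}$. Summing over $s$ proves (d). ∎

This completes the proof of Theorem 2.

**Infinitely many pairs.** The set $S_*$ may be chosen to contain an arbitrarily large prime $\mathfrak q$. Every commutator in $\Gamma$ lies in $J_{\mathfrak q}$, so its trace is congruent to $n+1$ modulo $\mathfrak q$. A nontrivial element of $\Gamma$ has trace different from $n+1$, because $G$ is compact at the second real place. Traces are determined by the hyperbolic metric. Hence a given manifold arises for only finitely many $\mathfrak q$. This completes the proof of Theorem 1. ∎
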